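\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dz}[1]{\left\|#1\right\|_{\bbT}}

\begin{document}
\title[Poisson statistics over Markov shifts]{Poisson statistics for one dimensional Schr\"odinger operators over Markov shifts}
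\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local eigenvalue statistics of the one dimensional Anderson model are Poisson at every energy, for every nondegenerate single site distribution. In particular, this settles the case of the Anderson--Bernoulli model at every coupling. We need no moments and no regularity of the density of states, and finite spectral edges are included.

The same result holds for potentials sampled from inhomogeneous Markov chains satisfying a Doeblin condition. For nonconstant H\"older potentials over the doubling map, and over other one sided subshifts of finite type with a fixed point, it holds at every coupling outside countably many values of the integrated density of states. In the stationary cases we also show that the empirical law of the unfolded level spacings is asymptotically exponential.

The proofs adapt a method from Hafouta's work on Markov shifts. We write the eigenvalue count as a sum of functions of the entire future, which are regular only on average, and we condition on the future. Doing so at a stopping time gives a substitute for Minami's estimate.
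\end{abstract}
\maketitle

\section{Introduction}
Let $(V_j)_{j\geq0}$ be iid random variables with a continuous distribution function $F$, and let $0<t<1$. By Poisson's limit theorem, the points $n(F(V_j)-t)$, $j<n$, converge to a Poisson process of intensity one. The $V_j$ are the eigenvalues of a diagonal matrix. A basic prediction in the theory of disordered systems is that, in one dimension, the same limit appears for the Schr\"odinger operator
\begin{equation}\label{H}
(H_n\psi)(j)=\psi(j+1)+\psi(j-1)+V_j\psi(j),\quad 0\leq j<n,\qquad \psi(-1)=\psi(n)=0.
\end{equation}
The role of $F$ is then played by the integrated density of states $N$. Applying $N$ to the eigenvalues is called unfolding.

\subsection{Poisson statistics for regular distributions}
The first result of this type is due to Molchanov \cite{Mol}, for a continuum model driven by a diffusion. Minami \cite{Min} treated iid potentials with a bounded density, in the localized regime and in any dimension. His main estimate bounds the probability of finding two eigenvalues in an interval $I$ by $C(n|I|)^2$. Germinet and Klopp \cite{GK} used estimates of this kind to obtain the statistics of the unfolded eigenvalues and of their spacings. The proof of Minami's estimate averages over the values of single variables $V_j$, and so it is not available for discrete laws.

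\subsection{Singular distributions}
The main example is the Anderson--Bernoulli model, in which $V_j$ takes two values. Localization for this model was proved in 1987 by Carmona, Klein and Martinelli \cite{CKM}; see \cite{Hur} for singular laws with heavy tails. Its eigenvalue statistics are much less understood. Klopp \cite{Klo} showed that in one dimension a weak Minami estimate follows from a Wegner estimate and localization. Bourgain \cite{Bou} proved Poisson statistics for H\"older regular laws, and for the Bernoulli model at certain small algebraic couplings, where $N$ is smooth. Hislop and Nakano \cite{HN} obtained unfolded Poisson statistics at noncritical energies of models built from two polymers; as we understand it, their argument needs hypotheses on the H\"older exponents of $N$ and of its inverse.

The difficulty is that a bound by a power of $|I|$ helps only when the mass $N(I)$ is not too small compared with another power of $|I|$. For the Bernoulli model the H\"older exponent of $N$ tends to zero as the coupling grows \cite{ST}, and $dN$ acquires a singular part \cite{CKM}. At a spectral edge $N(I)$ is smaller than every power of $|I|$. In this paper we never compare $N(I)$ with $|I|$, and we obtain Poisson statistics for all nondegenerate laws and all energies.

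\subsection{Weakly dependent and nonstationary potentials}
For potentials generated by the doubling map, localization has been proved at small coupling \cite{BS,ADZ2}, and for monotone sampling functions at large coupling \cite{PWP}. Block factors are treated in \cite{ADZ2,DGK}, and positivity of the Lyapunov exponent in \cite{ADZ1}. We are not aware of earlier results on the local statistics for general H\"older potentials over the doubling map, or for discrete nonstationary potentials. Our theorems cover both.

Our starting point is the paper of Hafouta \cite{Haf} on Gaussian limit theorems for sums of functions of the whole path of a Markov chain. We take two ideas from it. The first is that conditioning on the future controls such sums even when the summands can be approximated by finitely many coordinates only in the mean. The second is to divide time into blocks according to the size of the sum, and not according to length, which removes the need for stationarity. Since we condition on rare events, we need estimates which hold for every value of the future, and we prove them directly.

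The sum that we study is the difference between the Pr\"ufer phases at two nearby energies. It crosses integers only upwards, and at a crossing it essentially starts afresh. This mechanism is familiar in rotation invariant and diffusion models, see \cite{KS,VV,AD}. We show that the expected growth of the difference is almost independent of the state from which it starts. Hence a first eigenvalue in $I$ does not make a second one more likely (Lemma \ref{Minami}). Neither localization nor a Wegner estimate is used.

\section{Preliminaries and main results}
\subsection{Mixing and nondegeneracy conditions}
Let $(X_j)_{j\geq0}$ be a process, and let $\cF_j=\sigma\{X_i:i\geq j\}$ be its future from time $j$. We work under \textbf{one} of the following two assumptions.

\begin{assumption}\label{AssA}
$(X_j)$ is a Markov chain, possibly inhomogeneous, and $V_j=f_j(X_j)$ for real measurable functions $f_j$. There are backward kernels $P_j(y,\cdot)=\bbP(X_j\in\cdot\,|X_{j+1}=y)$, probability measures $\nu_j$ and a constant $c_0>0$ such that:

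(i) $P_j(y,\cdot)\geq c_0\nu_j$ for all $j$ and $y$;

(ii) the laws of $f_j$ under $P_j(y,\cdot)$, over all $j$ and $y$, form a tight family;

(iii) the weak closure of the set of laws of $f_j$ under $\nu_j$, $j\geq0$, contains no point mass.
\end{assumption}

Every nonconstant iid potential satisfies this assumption with $c_0=1$.

\begin{assumption}\label{AssB}
$(X_j)$ is the coordinate process of a topologically mixing one sided subshift of finite type $(\Omega,T)$, under the equilibrium state $\mu$ of a H\"older function. Moreover, $V_j=f(X_j,X_{j+1},\dots)$ for a H\"older function $f:\Omega\to\bbR$.
\end{assumption}

Let $E_{n,1}<\dots<E_{n,n}$ be the eigenvalues of $H_n$, and let $\cN_n(I)$ be the number of those which lie in $I$. By the \emph{stationary case} we mean that $(V_j)$ is stationary. In that case
$$
N(E)=\lim_{n\to\infty}n^{-1}\bbE\,\cN_n((-\infty,E])
$$
exists and is a continuous distribution function (see \cite{DS}). We write $N(I)=N(E')-N(E)$ for $I=(E,E']$. Under Assumption \ref{AssB} we also use the Lyapunov exponent
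$$
L(E)=\lim_{n\to\infty}\frac1n\bbE\ln\|S(E-V_0)\cdots S(E-V_{n-1})\|,\qquad S(u)=\begin{pmatrix}0&-1\\1&u\end{pmatrix},
$$
and the countable group $\cG=\{\int\kappa\,d\mu:\kappa\in C(\Omega,\bbZ)\}$. We denote by $H_\infty$ the operator \eqref{H} on $\ell^2(\bbN_0)$, with $\psi(-1)=0$.

\begin{definition}
Under Assumption \ref{AssA} \textbf{every} $E_0\in\bbR$ is called admissible. Under Assumption \ref{AssB} we call $E_0$ admissible if $L(E_0)>0$, $N(E_0)\notin\cG$, and almost surely $E_0$ is not an eigenvalue of $H_\infty$.
\end{definition}

\subsection{Limit theorems}
Our main result is the following.

\begin{theorem}\label{Main}
Let one of Assumptions \ref{AssA} or \ref{AssB} hold, and let $E_0$ be admissible. Fix $m$, let $e_{n,0}\leq\dots\leq e_{n,m}$ all converge to $E_0$, and set $I_{n,i}=(e_{n,i-1},e_{n,i}]$.

(i) If $\bbE\,\cN_n(I_{n,i})\to\la_i<\infty$ for each $i$, then $(\cN_n(I_{n,i}))_{i=1}^m$ converges in distribution to a vector of independent Poisson variables with means $\la_1,\dots,\la_m$.

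(ii) In the stationary case $\bbE\,\cN_n(I_{n,i})-nN(I_{n,i})\to0$.
\end{theorem}

In particular, if $N'(E_0)$ exists and is positive, then the points $n(E_{n,k}-E_0)$ converge to a Poisson process of intensity $N'(E_0)$. Without differentiability we consider the unfolded process
$$
\Xi_{n,t}=\sum_{k=1}^n\delta_{n(N(E_{n,k})-t)},\qquad 0<t<1 .
$$
Let $\Pi$ be the Poisson process of intensity one on $\bbR$.

\begin{theorem}\label{Unfold}
(i) Let Assumption \ref{AssA} hold, in the stationary case. Then $\Xi_{n,t}\to\Pi$ in distribution whenever $N^{-1}\{t\}$ is a single point. If $t$ is the value of $N$ on a gap, the convergence holds on each of the half lines $(-\infty,0)$ and $(0,\infty)$.

(ii) Let Assumption \ref{AssB} hold. Suppose that $T$ has a fixed point and that $f$ is not constant. Then $\Xi_{n,t}\to\Pi$ in distribution for all but countably many $t\in(0,1)$.
\end{theorem}

The next result concerns a single realization of the potential.

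\begin{theorem}\label{Spacing}
In both cases of Theorem \ref{Unfold}, for every $s>0$,
$$
\frac1n\#\left\{1\leq k<n:\ n\big(N(E_{n,k+1})-N(E_{n,k})\big)>s\right\}\to e^{-s}\quad\text{in probability}.
$$
\end{theorem}

\begin{remark}
Without a Doeblin condition some exceptional energies are to be expected; compare with the clock statistics at the critical energies of polymer models \cite{HN}. Our proofs do not cover potentials which depend on both the infinite past and the infinite future, and they are specific to dimension one.
\end{remark}

\section{Eigenvalue counts: reduction to sums along a one sided shift}
We identify $\bbT=\bbR/\bbZ$ with the projective line by means of $v_x=(\sin\pi x,\cos\pi x)^{\mathsf T}$, and write $Ax$ for the action of $A\in \mathrm{SL}_2(\bbR)$. Let $\dz{x}$ be the distance from $x$ to $\bbZ$. We have
\begin{equation}\label{sin}
|\sin\pi(Ax-Ax')|=\frac{|\sin\pi(x-x')|}{\|Av_x\|\,\|Av_{x'}\|}.
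\end{equation}
The matrix $S(u)$ acts on $r=\tan\pi x$ by $r\mapsto-1/(r+u)$. A lift of this map to $\bbR$ is given by
$$
F_u(x)=\frac12+\frac1\pi\arctan(u+\tan\pi x),\qquad |x|<\tfrac12,
$$
extended by continuity and by $F_u(x+1)=F_u(x)+1$. It is smooth in $(u,x)$ and strictly increasing in $x$. With $\phi(u,x)=F_u(x)-x$ we have
\begin{equation}\label{F}
0\leq\partial_uF_u\leq1,\qquad -\tfrac12<\phi<\tfrac32 .
\end{equation}

We let the phase run from right to left. For $0\leq a\leq b$ and $I=(E,E']$ set
\begin{gather*}
\Theta_{a,b}(E,x)=F_{E-V_a}\circ\cdots\circ F_{E-V_{b-1}}(x),\qquad R_{a,b}(E,x)=\Theta_{a,b}(E,x)-x,\\
\Delta_{a,b}(I,x)=\Theta_{a,b}(E',x)-\Theta_{a,b}(E,x),\qquad \la_{a,b}(I)=\bbE\,\Delta_{a,b}(I,0).
\end{gather*}
Then $\Theta_{a,b}$ is $\cF_a$-measurable, and it lifts $A_{a,b}(E)=S(E-V_a)\cdots S(E-V_{b-1})$. The function $R_{a,b}(E,\cdot)$ is $1$-periodic and its oscillation is at most $1$. Also, $0\leq\Delta_{a,b}\leq2(b-a)$. We recall Sturm's oscillation theorem in this notation.

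\begin{lemma}\label{Sturm}
$\cN_n((-\infty,E])=\lfloor\Theta_{0,n}(E,0)+\frac12\rfloor$.
\end{lemma}
\begin{proof}
For a solution $\psi$ of the eigenvalue equation, $S(E-V_j)$ maps $(-\psi(j+1),\psi(j))$ to $(-\psi(j),\psi(j-1))$. Thus $E$ is an eigenvalue exactly when $\Theta_{0,n}(E,0)\in\bbZ+\frac12$. This function of $E$ is continuous and strictly increasing. It lies in $[0,\frac14]$ for very negative $E$, since $F_u$ maps $[0,\frac14]$ into itself for $u\leq-2$.
\end{proof}

Up to a bounded error the eigenvalue count is therefore the sum $\sum_{j<n}\phi(E-V_j,\Theta_{j+1,n}(E,0))$, whose $j$-th term is a function of $X_j,X_{j+1},\dots$.

Write $\bbE_b$ and $\bbP_b$ for conditioning on $\cF_b$. We use the versions given by the backward kernels (see Section \ref{SecB} for Assumption \ref{AssB}), so they are defined for every value of the future. We write $I\to E_0$ when both endpoints of $I$ tend to $E_0$.

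\begin{definition}
An energy $E_0$ is \emph{regular} if the following limits hold, uniformly in $a\leq b$, in the initial phases and in the value of the future.
\begin{itemize}
\item[(R1)] $\bbE_b|R_{a,b}(E,x)-R_{a,b}(E,x')|\to0$ as $(E,\dz{x-x'})\to(E_0,0)$.
\item[(R2)] $\bbE_b\dz{\Delta_{a,b}(I,x)}\to0$ as $I\to E_0$.
\item[(R3)] $\bbE_b\,\Delta_{a,b}(I,x)-\la_{a,b}(I)\to0$ as $I\to E_0$.
\item[(R4)] $\bbP\big(\dz{\Theta_{0,n}(E,0)+\frac12}\leq\eta\big)\to0$ as $(E,\eta,n)\to(E_0,0,\infty)$.
\end{itemize}
\end{definition}

Because of the uniformity, (R1)--(R3) may be applied with $\cF_b$-measurable initial phases. In Section \ref{SecReg} we prove the following result.

\begin{proposition}\label{Reg}
Under either assumption, every admissible energy is regular.
\end{proposition}

Condition (R1) allows us to restart two phases from a common point. Let $a\leq b\leq c$, $w=\Theta_{b,c}(E,x)$ and $w'=\Theta_{b,c}(E',x)$. Since $\Theta_{a,c}=\Theta_{a,b}\circ\Theta_{b,c}$, for every $z\in\bbR$ we have
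\begin{equation}\label{glue}
\begin{split}
\Delta_{a,c}(I,x)&=\Delta_{b,c}(I,x)+\Delta_{a,b}(I,z)+\mathfrak r,\\
\mathfrak r&=\big(R_{a,b}(E',w')-R_{a,b}(E',z)\big)-\big(R_{a,b}(E,w)-R_{a,b}(E,z)\big).
\end{split}
\end{equation}
We always have $|\mathfrak r|\leq2$. Suppose that (R1) holds, that $z$ is $\cF_b$-measurable, and that $\dz{w-z}$ and $\dz{w'-z}$ tend to $0$ in probability as $I\to E_0$. Then $\mathfrak r\to0$ in $L^1$.

\section{Examples and applications}
\subsection{The Anderson--Bernoulli model}
Let $V_j$ be iid, equal to $\beta\neq0$ with probability $p\in(0,1)$ and to $0$ otherwise. The support of $dN$ is $[-2,2]\cup[\beta-2,\beta+2]$. If $|\beta|\leq4$, then $\Xi_{n,t}\to\Pi$ for every $t\in(0,1)$. If $|\beta|>4$, the same holds except at the value of $N$ on the gap, where it holds on each side. Theorem \ref{Main} also applies at the bottom of the spectrum, and shows that $nN(E_{n,1})$ converges in distribution to a standard exponential variable.

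\subsection{Nonstationary potentials}
Assumption \ref{AssA} holds for $V_j=w_j+X_j$, where $(w_j)$ is any bounded deterministic sequence and the $X_j$ are iid and nonconstant. It also holds for $V_j=f(X_j)$, where $f$ is nonconstant and $(X_j)$ is an inhomogeneous chain on a finite set, all of whose initial and transition probabilities are at least $c_0$. By Bayes' formula one can then take $\nu_j$ to be the law of $X_j$.

\subsection{The doubling map}
Let $v$ be a nonconstant H\"older function on $[0,1]$, let $\omega$ be uniformly distributed on $[0,1)$, and let $V_j=\beta v(2^j\omega\bmod1)$. The binary digits of $\omega$ satisfy Assumption \ref{AssB}, and $\cG$ is the group of dyadic rationals. Theorems \ref{Unfold} (ii) and \ref{Spacing} apply for every $\beta\neq0$. Here the direction of the conditioning matters: when $v$ is injective, $V_0$ determines all the later values of the potential.

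\section{Contraction on average: proof of Proposition \ref{Reg}}\label{SecReg}
Under both assumptions the conditional laws of the $V_j$ are tight. As $\phi$ is bounded and smooth, it follows that for each fixed $k$,
\begin{equation}\label{short}
\sup_{b-a\leq k}\bbE_b|\Theta_{a,b}(E,x)-\Theta_{a,b}(E_0,x')|\to0\quad\text{as }(E,x-x')\to(E_0,0).
\end{equation}
In each case we will also prove the synchronization property
\begin{equation}\label{sync}
\bbE_b\dz{\Theta_{a,b}(E_0,x)-\Theta_{a,b}(E_0,x')}\to0\quad\text{as }b-a\to\infty.
\end{equation}
Both limits are uniform in all the remaining variables.

Together they imply (R2). Indeed, fix $k$. For $b-a\leq k$ we use \eqref{short}. Otherwise $\Delta_{a,b}(I,x)=\Theta_{a,a+k}(E',w')-\Theta_{a,a+k}(E,w)$ with $\cF_{a+k}$-measurable $w,w'$. Condition on $\cF_{a+k}$ and use \eqref{short} to replace $E,E'$ by $E_0$. By \eqref{sync}, the expected distance of the result from $\bbZ$ is as small as we wish when $k$ is large.

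\subsection{Inhomogeneous Markov chains}
Let Assumption \ref{AssA} hold. Let $\cK$ be the weak closure of the set of laws of $E-f_j$ under $\nu_j$, where $j\geq0$ and $|E-E_0|\leq1$. It is compact and contains no point mass.

Let $\mathfrak m$ be either the counting measure or the Lebesgue measure on $\bbT$. For $g\in\mathrm{SL}_2(\bbR)$ consider the isometry $U_gh=(dg_*\mathfrak m/d\mathfrak m)^{1/2}\,h\circ g^{-1}$ of the real space $L^2(\mathfrak m)$. For random $g$ we define $\bbE U_g$ through its matrix coefficients. By Fubini's theorem $\bbE U_{gg'}=\bbE U_g\,\bbE U_{g'}$ for independent $g,g'$. The next lemma is a version of an argument of Furstenberg \cite{Fur}; for the counting measure, compare with the dissolving of atoms in \cite{GoK}.

\begin{lemma}\label{Gap}
There is $\rho<1$ such that, for both choices of $\mathfrak m$, we have $\|\bbE U_{S(u)S(w)}\|\leq\rho$ whenever $u,w$ are independent and their laws are in $\cK$.
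\end{lemma}
\begin{proof}
Otherwise there are random matrices $g_n$ of this form and unit vectors $h_n,h_n'$ such that $\bbE\|U_{g_n}h_n-h_n'\|^2\to0$. The probability measures $\alpha_n=h_n^2\mathfrak m$ and $\alpha_n'=(h_n')^2\mathfrak m$ then satisfy $\bbE\|(g_n)_*\alpha_n-\alpha_n'\|_{TV}\to0$. Pass to a subsequence along which $\alpha_n\to\alpha$, $\alpha_n'\to\alpha'$ and the two laws in $\cK$ converge. For continuous $h$, we have $\int h\circ g\,d\alpha_n\to\int h\circ g\,d\alpha$ locally uniformly in $g$. Hence $(S(u)S(w))_*\alpha=\alpha'$ for all $u,w$ in the supports of the limiting laws.

Each support contains two points. Varying $w$, we see that $\alpha$ is invariant under a nontrivial translation of the coordinate $r=\tan\pi x$. So $\alpha$ is the point mass at $r=\infty$, and $S(w)_*\alpha$ is the point mass at $r=0$. Then $\alpha'$ is the point mass at $-1/u$ for two different values of $u$, a contradiction.
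\end{proof}

Given $\cF_b$, we generate $X_{b-1},X_{b-2},\dots$ by Doeblin's splitting. At each integer $j<b$ toss an independent coin with success probability $c_0$. After a success draw $X_j$ from $\nu_j$, and otherwise from $(P_j(X_{j+1},\cdot)-c_0\nu_j)/(1-c_0)$. Call $j$ \emph{free} if the coins at $j$ and $j-1$ are both successes. Let $\cH$ be generated by the coins and by the $X_j$ at the sites which are not free. No other variable depends on a free $X_j$. So, given $\cH$, the free $X_j$ are independent with laws $\nu_j$.

\begin{lemma}\label{Atoms}
For every $\ve>0$ there are $k$ and $\eta>0$ such that, if $b-a\geq k$ and $|E-E_0|\leq1$, then
$$
\bbP_b\big(\dz{A_{a,b}(E)^{\pm1}x-x'}\leq\eta\big)\leq\ve\quad\text{for all }x,x'.
$$
Moreover, \eqref{sync} holds.
\end{lemma}
\begin{proof}
Choose $p$ with $\rho^p<\ve/2$. Then choose $k$, and then $M$, so that any given window of $k$ consecutive sites in $[a,b)$ has the following property with probability at least $1-\ve/2$: it contains $p$ disjoint pairs of adjacent free sites, and $|E-V_j|\leq M$ at its sites which are not free.

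Condition on $\cH$, on this event, and let $B$ be the product over the window. Its factors $S(u_j)$ are independent, each $u_j$ has a law in $\cK\cup\{\delta_u:|u|\leq M\}$, and $p$ disjoint adjacent pairs have laws in $\cK$. The laws of all products with these properties form a compact set. For each of them, Lemma \ref{Gap} with the counting measure gives
$$
\bbP(Bx=x')=\langle\bbE U_B1_{\{x\}},1_{\{x'\}}\rangle\leq\rho^p<\ve/2 .
$$
By compactness and the portmanteau theorem there is $\eta>0$ such that $\bbP(\dz{B^{\pm1}x-x'}\leq\eta)\leq\ve/2$ for all these laws and all $x,x'$. For $A_{a,b}$ we use the leftmost window, for its inverse we use the rightmost one, and we also condition on the factors outside the window. This proves the first statement.

Next, let $A=A_{a,b}(E_0)$. For the Lebesgue measure, $\langle U_A1,1\rangle=\int_\bbT\|A^{-1}v_x\|^{-1}dx\geq\|A\|^{-1}$. So $\bbE_b[\|A\|^{-1}|\cH]\leq\rho^p$ if $[a,b)$ contains $p$ disjoint pairs of adjacent free sites. Therefore $\|A\|\to\infty$ in probability as $b-a\to\infty$, uniformly. Furthermore,
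$$
\|Av_x\|\geq\max_{w\in\{0,1/2\}}|\det(v_x,A^{-1}v_w)|\geq\frac{\|A\|}{\sqrt2}\min_{w\in\{0,1/2\}}|\sin\pi(x-A^{-1}w)| .
$$
By the first statement, $\|Av_x\|\to\infty$ in probability, uniformly in $x$. Now \eqref{sync} follows from \eqref{sin}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Reg} under Assumption \ref{AssA}]
Lemma \ref{Atoms} gives (R4) and \eqref{sync}, and hence also (R2). For $0\leq x'-x<1$,
$$
\Theta_{a,b}(E,x')-\Theta_{a,b}(E,x)=\mathrm{Leb}\{w\in\bbT:A_{a,b}(E)^{-1}w\in[x,x']\bmod1\}.
$$
By Lemma \ref{Atoms}, this has conditional expectation at most $\ve$ when $x'-x\leq\eta$ and $b-a\geq k$. For $b-a<k$ we use \eqref{short}. This proves (R1).

For (R3), take two values of the future at time $b$ and two initial phases $x,\tilde x$. Generate the two chains with the same coins, and let them coincide from the first success on. If this success occurs at the site $b-G$, then $G$ is geometric. Let $\Delta$ and $\tilde\Delta$ be the two resulting values of $\Delta_{a,b}(I,\cdot)$. Since $\la_{a,b}(I)$ is an average of conditional expectations, it is enough to show that $\Delta-\tilde\Delta\to0$ in $L^1$, uniformly. Applying \eqref{glue} at the site $\max(a,b-G)$, with $z=0$, gives $|\Delta-\tilde\Delta|\leq2G+4$. So convergence in probability suffices.

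Fix $k$. If $b-a\leq2k$, both variables tend to zero by \eqref{short}. Otherwise let $b'=b-2k$, and let $z,\tilde z$ be the phases of the two copies at the site $b'$ and the energy $E_0$. By \eqref{short}, \eqref{glue} and (R1),
$$
\Delta-\Delta_{a,b'}(I,z)\to0\quad\text{and}\quad\tilde\Delta-\tilde\Delta_{a,b'}(I,\tilde z)\to0
$$
in probability as $I\to E_0$. On $\{G\leq k\}$ the two potentials agree to the left of $b-k$. On this event $\tilde\Delta_{a,b'}=\Delta_{a,b'}=R_{a,b'}(E',\cdot)-R_{a,b'}(E,\cdot)$, and \eqref{sync} applies to the sites between $b'$ and $b-k$. Thus $\dz{z-\tilde z}\to0$ in probability as $k\to\infty$, uniformly. We conclude from (R1), letting $I\to E_0$ and then $k\to\infty$.
\end{proof}

\subsection{One sided subshifts}\label{SecB}
Let Assumption \ref{AssB} hold. By the Ruelle--Perron--Frobenius theorem (see \cite{PP}), $\mu$ has full support and there is a positive H\"older function $g$ with the following properties. The operator $\cL h(y)=\sum_{Ty'=y}g(y')h(y')$ satisfies $\bbE[h|\cF_1]=(\cL h)\circ T$, and for some $\vartheta<1$,
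\begin{equation}\label{RPF}
\|\cL^jh-\mu(h)\|_\infty\leq C\vartheta^j\|h\|_{\mathrm{Lip}}.
\end{equation}
Here we use a standard metric on $\Omega$ in which $f$ and $g$ are Lipschitz.

Let $Y_0=y,Y_1,\dots$ be the Markov chain with transition operator $\cL$. It prepends symbols $\xi=(\xi_1,\xi_2,\dots)$ to $y$, so that $Y_j=\xi_j\cdots\xi_1y$. We denote the law of $\xi$ by $\bbP^y$. Given that $(X_b,X_{b+1},\dots)=y$, we have $V_{b-j}=f(Y_j)$, and this defines $\bbE_b$. Put
$$
A_j=S(E-f(Y_j))\cdots S(E-f(Y_1)),\qquad\theta_j(E,x)=F_{E-f(Y_j)}\circ\cdots\circ F_{E-f(Y_1)}(x).
$$
The next proof combines arguments of Furstenberg and Kifer \cite{FK}, Ruelle \cite{Rue} and Johnson \cite{Joh}.

\begin{lemma}\label{Expand}
If $L(E_0)>0$ and $N(E_0)\notin\cG$, then there is $k$ such that, at $E=E_0$, we have $\bbE^y\ln\|A_kv_x\|>0$ for all $y$ and $x$.
\end{lemma}
\begin{proof}
Write $L=L(E_0)$, and suppose that for every $k$ the inequality fails at some $(y_k,x_k)$.

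\emph{Step 1: an invariant section.} The pair $(Y_j,A_jx)$ is a Feller chain on $\Omega\times\bbT$, and $\Phi(y,x)=\bbE^y\ln\|A_1v_x\|$ is continuous. Average the laws of the first $k$ states of the chain started at $(y_k,x_k)$, and take a limit point. This gives a stationary measure $\hat\mu$ with $\int\Phi\,d\hat\mu\leq0$. Passing to a component, we may take $\hat\mu$ ergodic. By \eqref{RPF} its first marginal is $\mu$.

By Oseledets' theorem, for $\mu$-a.e. $y$ and $\bbP^y$-a.e. $\xi$, the most contracted directions of $A_j$ converge to a direction $\zeta(y,\xi)$ with exponent $-L$, and all the other directions have exponent $L$. Call such $(y,\xi)$ typical. By the ergodic theorem, for $\hat\mu$-a.e. $(y,x)$ the direction $x$ almost surely has exponent $\int\Phi\,d\hat\mu\leq0$. So $x=\zeta(y,\xi)$. Given $y$, the variables $x$ and $\xi$ are independent. Hence $\zeta(y,\xi)=\zeta(y)$ almost surely depends only on $y$. By stationarity,
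\begin{equation}\label{inv}
S(E_0-f(y))\,\zeta(Ty)=\zeta(y)\quad\text{for $\mu$-a.e. }y.
\end{equation}

\emph{Step 2: continuity.} Fix a cylinder $[i]$ of length one. Since $\ln g$ is H\"older, the laws $\bbP^y$, $y\in[i]$, are mutually equivalent. By Fubini's theorem we can fix one $\xi$ such that, for $\mu$-a.e. $y\in[i]$, the pair $(y,\xi)$ is typical and $\zeta(y,\xi)=\zeta(y)$. Fix such a point $y_*$. Let $v'=v_{\zeta(y_*)}$ and choose $v$ with $\det(v,v')=1$. Let $C_j$ be the matrix with columns $e^{-Lj}A_j(y_*,\xi)v$ and $e^{Lj}A_j(y_*,\xi)v'$. Then $\det C_j=1$ and $\|C_j^{\pm1}\|=e^{o(j)}$. The value $f(\xi_j\cdots\xi_1y)$ depends on $y$ only by an exponentially small amount. So, uniformly in $y\in[i]$,
$$
C_j^{-1}S\big(E_0-f(\xi_j\cdots\xi_1y)\big)C_{j-1}\to\mathrm{diag}(e^L,e^{-L}).
$$
For large $j$ these matrices preserve the cone $\{|w_2|\leq|w_1|\}$, and in it they multiply $|w_1|$ by at least $e^{2L/3}$. Therefore $\|A_j(y,\xi)\|\geq e^{Lj/2}$ for all large $j$ and all $y\in[i]$. The most contracted directions of $A_j$ and $A_{j+1}$ differ by $O(\|A_j\|^{-2})$, so these directions converge uniformly on $[i]$. Thus $\zeta$ has a continuous version, and for it \eqref{inv} holds everywhere.

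\emph{Step 3: the value of $N$.} Since $\Omega$ is totally disconnected, $\zeta$ has a continuous lift $\bar\zeta:\Omega\to\bbR$. The function $\kappa(y)=F_{E_0-f(y)}(\bar\zeta(Ty))-\bar\zeta(y)$ is continuous and integer valued, and
$$
\Theta_{0,n}(E_0,\bar\zeta\circ T^n)=\bar\zeta+\sum_{j<n}\kappa\circ T^j .
$$
By Lemma \ref{Sturm}, $N(E_0)=\int\kappa\,d\mu\in\cG$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Reg} under Assumption \ref{AssB}]
We begin with Le Page's argument \cite{LeP}. By compactness, the expectation in Lemma \ref{Expand} is bounded below by a positive constant for all $E$ in a neighborhood of $E_0$. We work in this neighborhood. As $\ln\|A_kv_x\|$ is bounded, Taylor's formula gives $\sup_{E,y,x}\bbE^y\|A_kv_x\|^{-2\alpha}<1$ for some $\alpha\in(0,1)$. By the Markov property, $\bbE^y\|A_jv_x\|^{-2\alpha}\leq C\gamma^j$ for some $\gamma<1$. Now \eqref{sin} and the Cauchy--Schwarz inequality give
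\begin{equation}\label{contr}
\bbE^y\dz{\theta_j(E,x)-\theta_j(E,x')}\leq C\gamma^j\dz{x-x'}^\alpha .
\end{equation}
This contains \eqref{sync}, and so (R2) holds. Write
$$
\theta_l(E,x)-x=\sum_{j<l}\phi_j(E,x),\qquad\phi_j(E,x)=\phi\big(E-f(Y_{j+1}),\theta_j(E,x)\big).
$$
Since $\phi$ is Lipschitz and periodic in its second variable, summing \eqref{contr} proves (R1).

For (R3) we follow the proof of the Perron--Frobenius theorem in \cite{Haf}: we first approximate the summand in the mean, and then apply mixing to the approximation. Let $h_r=\phi(E-V_0,\Theta_{1,r+1}(E,0))$, viewed as a function on $\Omega$. Then $\|h_r\|_{\mathrm{Lip}}\leq C^{r+1}$. For $r\leq j$, the variable $h_r(Y_{j+1})$ is obtained from $\phi_j$ by restarting the phase from $0$ at step $j-r$. By \eqref{contr}, $\bbE^y|\phi_j-h_r(Y_{j+1})|\leq C\gamma^r$. Hence, by \eqref{RPF},
$$
|\bbE^y\phi_j(E,x)-\mu(h_r)|\leq C\gamma^r+C^{r+2}\vartheta^j .
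$$
Take $r=\lfloor\delta j\rfloor$ with $\delta>0$ small. We see that the oscillation of $\bbE^y\phi_j(E,x)$ in $(y,x)$ is at most $C\gamma_1^j$ for some $\gamma_1<1$, uniformly in $E$. On the other hand, $|\phi_j(E',x)-\phi_j(E,x)|\leq C^{j+1}|I|$. So the oscillation of $\bbE_b\Delta_{a,b}(I,x)$ in $x$ and in the future is at most
$$
2\sum_{j\geq0}\min\big(C\gamma_1^j,\,C^{j+1}|I|\big).
$$
This tends to $0$ with $|I|$, and (R3) follows.

Finally, since $L(E_0)>0$, almost surely there is a solution $\psi$ at energy $E_0$ which decays exponentially at $+\infty$, and it is unique up to a scalar. Let $\chi_j\in\bbT$ be the direction of $(-\psi(j),\psi(j-1))$. It is $\cF_j$-measurable, and $\chi_0=A_{0,j}(E_0)\chi_j$. Conditioning on $\cF_j$ and using \eqref{contr}, we get for $n\geq j$,
$$
\bbE\dz{\Theta_{0,n}(E,0)-\chi_0}\leq C^{j}|E-E_0|+C\gamma^j .
$$
So $\Theta_{0,n}(E,0)\to\chi_0$ in probability in $\bbT$, as $(E,n)\to(E_0,\infty)$. The equality $\chi_0=\frac12$ means that $E_0$ is an eigenvalue of $H_\infty$, and this has probability zero. This proves (R4).
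\end{proof}

\section{Limit theorems for the eigenvalues: proofs}
\subsection{Additivity and a substitute for Minami's estimate}
In this subsection $E_0$ is regular. We denote by $o(1)$ a quantity which tends to $0$ as $I\to E_0$, uniformly in the sites, the initial phase and the future.

\begin{lemma}\label{Add}
(i) For $a\leq b\leq c$ and $z=\Theta_{b,c}(E_0,0)$,
$$
\Delta_{a,c}(I,0)=\Delta_{b,c}(I,0)+\Delta_{a,b}(I,z)+\mathfrak r,\qquad|\mathfrak r|\leq2,\quad\bbE|\mathfrak r|=o(1).
$$

(ii) $\la_{a,c}(I)=\la_{a,b}(I)+\la_{b,c}(I)+o(1)$. In the stationary case $\la_{a,b}(I)=(b-a)N(I)+o(1)$.

(iii) $\bbE|\cN_n(I)-\Delta_{0,n}(I,0)|\to0$ as $I\to E_0$ and $n\to\infty$.
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{glue} and (R1), once we apply (R2) to the intervals between $E_0$ and the endpoints of $I$. Taking expectations and using (R3) gives the first claim of (ii). In the stationary case this claim gives $|\la_{0,kl}(I)-k\la_{0,l}(I)|\leq k\cdot o(1)$ for all $k,l$. Divide by $k$, let $k\to\infty$ with $I$ fixed, and use Lemma \ref{Sturm}.

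For (iii), write $\Delta=\Delta_{0,n}(I,0)$ and $w=\Theta_{0,n}(E,0)+\frac12$. Then $\cN_n(I)=\lfloor w+\Delta\rfloor-\lfloor w\rfloor$. So $|\cN_n(I)-\Delta|$ is at most $1$, and it equals $\dz{\Delta}$ when $\dz{\Delta}<\dz{w}$. Now use (R2) and (R4).
\end{proof}

\begin{lemma}\label{Minami}
$\bbE_b\big(\Delta_{a,b}(I,x)-1\big)_+\leq\big(\la_{a,b}(I)+o(1)\big)^2$.
\end{lemma}
\begin{proof}
Write $\Delta_j=\Delta_{j,b}(I,x)$, so that $\Delta_b=0$. The maps $F_u$ are increasing in $x$, nondecreasing in $u$, and commute with integer translations. Hence $\Delta_j\geq1$ implies $\Delta_{j-1}\geq1$. By \eqref{F}, $\Delta_{j+1}<1$ implies $\Delta_j\leq1+|I|$.

On $\{\Delta_a\geq1\}$ let $\tau$ be the largest $j\in[a,b]$ with $\Delta_j\geq1$. Then
$$
\{\tau=j\}=\{\Delta_j\geq1>\Delta_{j+1}\}\in\cF_j .
$$
On this event the phases $w=\Theta_{j,b}(E,x)$ and $w'=\Theta_{j,b}(E',x)$ satisfy $0\leq w'-w-1\leq|I|$. Apply \eqref{glue} at the site $j$ with $z=w$, and condition on $\cF_j$. By (R1), (R3) and Lemma \ref{Add} (ii), on $\{\tau=j\}$ we get
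$$
\bbE_j(\Delta_a-1)\leq\la_{a,j}(I)+o(1)\leq\la_{a,b}(I)+o(1).
$$
Summing over $j$ gives $\bbE_b(\Delta_a-1)_+\leq(\la_{a,b}(I)+o(1))\,\bbP_b(\Delta_a\geq1)$. By Markov's inequality and (R3), the last probability is at most $\la_{a,b}(I)+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
By Proposition \ref{Reg}, $E_0$ is regular. Part (ii) follows from parts (ii) and (iii) of Lemma \ref{Add}. Let us prove (i). From now on $o(1)$ refers to $n\to\infty$. Write $I_i=I_{n,i}$, $J=\bigcup_iI_i$ and $\la=\sum_i\la_i$. Note that $\Delta_{a,b}(J,x)=\sum_i\Delta_{a,b}(I_i,x)$. By Lemma \ref{Add} (iii), $\la_{0,n}(I_i)\to\la_i$.

We first divide the sites into blocks of almost equal expected count. Fix $q\in\bbN$ and put $\Lambda_a=\la_{a,n}(J)$. Then $\Lambda_n=0$ and $\Lambda_0\to\la$. Since $\la_{a,a+1}(J)\leq|J|$, Lemma \ref{Add} (ii) gives $\Lambda_a-\Lambda_{a+1}=o(1)$, uniformly in $a$. For $0\leq l<q$ let $b_l$ be the largest $a\leq n$ with $\Lambda_a\geq l\Lambda_0/q$, and let $b_q=0$. Then $n=b_0\geq\dots\geq b_q$ and $\Lambda_{b_l}=l\la/q+o(1)$. Hence
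\begin{equation}\label{blocks}
\la_{b_l,b_{l-1}}(J)=\la/q+o(1),\qquad1\leq l\leq q .
\end{equation}
Define the nonnegative $\cF_{b_l}$-measurable variables
\begin{equation}\label{d}
d_{l,i}=\Delta_{b_l,b_{l-1}}\big(I_i,\Theta_{b_{l-1},n}(E_0,0)\big).
\end{equation}
By parts (i) and (iii) of Lemma \ref{Add}, $\cN_n(I_i)-\sum_ld_{l,i}\to0$ in $L^1$.

Next, fix $\sigma_1,\dots,\sigma_m\geq0$. The function
$$
\Psi(d)=e^{-\sum_i\sigma_id_i}-1+\sum_i(1-e^{-\sigma_i})d_i
$$
is Lipschitz on $[0,\infty)^m$, and it vanishes at the origin and at the standard basis vectors. Rounding $d$ to an integer vector shows that its $\ell^1$ distance from this finite set is at most $2\sum_i\dz{d_i}+(\sum_id_i-1)_+$. So (R2), Lemma \ref{Minami} applied to $J$, and \eqref{blocks} give $\bbE_{b_{l-1}}|\Psi(d_l)|\leq Cq^{-2}+o(1)$, where $C$ does not depend on $q$. Let
$$
\kappa_l=\sum_i(1-e^{-\sigma_i})\la_{b_l,b_{l-1}}(I_i),
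$$
so that $0\leq\kappa_l\leq\la/q+o(1)$. Using (R3) we get, uniformly in the future,
\begin{equation}\label{oneblock}
\bbE_{b_{l-1}}e^{-\sum_i\sigma_id_{l,i}}=1-\kappa_l+O(q^{-2})+o(1)=e^{-\kappa_l}+O(q^{-2})+o(1).
\end{equation}
The $\kappa_l$ are not random, and $\sum_l\kappa_l\to\sum_i(1-e^{-\sigma_i})\la_i$ by Lemma \ref{Add} (ii). Conditioning successively on $\cF_{b_{q-1}},\dots,\cF_{b_0}$, we obtain
$$
\bbE e^{-\sum_i\sigma_i\cN_n(I_i)}=\exp\Big(-\sum_i(1-e^{-\sigma_i})\la_i\Big)+O(q^{-1})+o(1).
$$
Letting $n\to\infty$ and then $q\to\infty$ completes the proof. \qed

\subsection{Proof of Theorem \ref{Unfold}}
Let $Q(t)=\max\{E:N(E)\leq t\}$. Then $N(Q(t))=t$, and $N(E)\in(t,t']$ if and only if $E\in(Q(t),Q(t')]$. Given $s_0<\dots<s_m$, set $e_{n,i}=Q(t+s_i/n)$. Then
$$
\Xi_{n,t}((s_{i-1},s_i])=\cN_n(I_{n,i}),\qquad nN(I_{n,i})=s_i-s_{i-1}.
$$
The $e_{n,i}$ have a common limit if $N^{-1}\{t\}$ is a point, and also if all the $s_i$ are positive or all are negative. When this limit is admissible, Theorem \ref{Main} gives the convergence of the finite dimensional distributions, and hence of the point processes. This proves (i).

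For (ii), note that $N^{-1}\{t\}$ is a point for all but countably many $t$. It remains to show that the energies which are not admissible have a countable image under $N$. By \cite[Theorem 1.1]{ADZ1}, the set $\{L=0\}$ is discrete for every nonconstant H\"older function on a subshift of finite type with a fixed point, and every fully supported ergodic measure with local product structure. This includes equilibrium states of H\"older functions, and we apply it to the natural extension of $(\Omega,\mu)$. The group $\cG$ is countable. Finally, $\delta_0$ is cyclic for $H_\infty$. So an energy which is an eigenvalue with positive probability is an atom of the expected spectral measure of $\delta_0$, and there are only countably many atoms. \qed

\subsection{Proof of Theorem \ref{Spacing}}
Fix $s>0$ and let $I_t=(Q(t),Q(t+s/n)]$. All the integrals below are over $0<t<1-s/n$. By the previous proof, for almost every $t$ the energy $Q(t)$ is regular and $I_t\to Q(t)$. We first show that for each $\sigma>0$,
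\begin{equation}\label{Z}
Z_n:=\int e^{-\sigma\cN_n(I_t)}dt\to\ell:=\exp\big(-s(1-e^{-\sigma})\big)\quad\text{in }L^2.
\end{equation}
Theorem \ref{Main} gives $\bbE Z_n\to\ell$, so we need only the second moment.

Fix $q$ and take $b_l=\lfloor(1-l/q)n\rfloor$. By Lemma \ref{Add} (ii), these blocks satisfy \eqref{blocks} with $J=I_t$ and $\la=s$, for almost every $t$. Define $d_l(t)$ by \eqref{d}, with the interval $I_t$ and $E_0=Q(t)$. Let $p_l(t)=1-e^{-\sigma d_l(t)}$. Then
$$
e^{-\sigma(d_l(t)+d_l(t'))}=1-p_l(t)-p_l(t')+p_l(t)p_l(t').
$$
Apply \eqref{oneblock} at $t$ and at $t'$, and condition successively. For almost every $(t,t')$ we get
$$
\left|\bbE e^{-\sigma(\cN_n(I_t)+\cN_n(I_{t'}))}-\ell^2\right|\leq\frac Cq+o(1)+\sum_{l=1}^q\bbE[p_l(t)p_l(t')],
$$
where $C$ depends only on $s$ and $\sigma$. The left hand side is at most $1$, so by dominated convergence
\begin{equation}\label{second}
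|\bbE Z_n^2-\ell^2|\leq\frac Cq+o(1)+\sum_{l=1}^q\bbE\Big(\int p_l(t)\,dt\Big)^2 .
\end{equation}

To bound the last sum, let $\Gamma(t)=\Theta_{b_l,n}(Q(t),0)-\Theta_{b_{l-1},n}(Q(t),0)$. By \eqref{F}, the oscillation of $\Gamma$ is at most $2(b_{l-1}-b_l)$. By Lemma \ref{Add} (i),
$$
d_l(t)=\Gamma(t+s/n)-\Gamma(t)-\mathfrak r(t),\qquad\bbE\int|\mathfrak r(t)|\,dt\to0 .
$$
The integral of $\Gamma(t+s/n)-\Gamma(t)$ telescopes, and so it is at most $2s(b_{l-1}-b_l)/n$. Since $0\leq p_l\leq\min(1,\sigma d_l)$, each term of the sum in \eqref{second} is at most $(2\sigma s/q)^2+o(1)$. Letting $n\to\infty$ and then $q\to\infty$ proves \eqref{Z}.

Finally, let $t_0=0$, $t_{n+1}=1$ and $t_k=N(E_{n,k})$ for $1\leq k\leq n$. Set
$$
W_n(s)=\frac1n\sum_{k=0}^n\big(n(t_{k+1}-t_k)-s\big)_+=\int1_{\{\cN_n(I_t)=0\}}\,dt .
$$
We have $|W_n(s)-Z_n|\leq e^{-\sigma}$. Since $\sigma$ is arbitrary, \eqref{Z} shows that $W_n(s)\to e^{-s}$ in probability for every $s>0$. The functions $W_n$ are convex, so their right derivatives lie between difference quotients. Hence these derivatives converge in probability to $-e^{-s}$. The right derivative of $W_n$ at $s$ is $-\frac1n\#\{0\leq k\leq n:n(t_{k+1}-t_k)>s\}$, and the theorem follows. \qed

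\end{document}
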